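\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cores}{Cores}
\DeclareMathOperator{\inv}{inv}

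\title[The fibration method in rank four]{Quadratic twists and the fibration method in rank four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve, up to a square factor, the norm equations that Harpaz and Wittenberg attach to a general closed point of degree four and an arbitrary splitting field. This gives the Hasse principle for fibre products of any number of conic bundles degenerating over such a point, and for general quartic polynomials represented by multiquadratic norm forms that obey the Hasse norm principle. The input is the $2$-converse theorem for elliptic curves of Selmer corank one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to carry out the fibration method for a class of pencils which degenerate over a closed point of degree four, with splitting fields of unbounded degree. The method rests on a conjecture of Harpaz and Wittenberg \cite[Conj.~9.1]{HW}, and we shall prove a substitute for it in which square factors are disregarded.

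Let $k$ be a number field. Let $P\in k[t]$ be a monic irreducible quartic of discriminant $\Delta$, and put $A=k[t]/(P)=k(\theta)$. For a finite place $w\nmid 6$ of $k$, we call the pair $(P,w)$ \emph{admissible} if
\[
P \text{ has Galois group } S_4, \qquad P\in \fo_w[t], \qquad \val_w(\Delta)=1 .
\]
Almost all quartics belong to an admissible pair, even if $w$ has to avoid a given finite set. Rational points will be produced through the following property of the ground field.

\begin{itemize}
\item[$(\mathrm{C}_k)$] \emph{If the $2^\infty$-Selmer group of an elliptic curve $E/k$ has corank one, then $\Sha(E)[2^\infty]$ is finite.}
\end{itemize}

For general $k$ this is a special case of the conjectured finiteness of Tate--Shafarevich groups. For $k=\QQ$ it is part of the Birch and Swinnerton-Dyer conjecture in Selmer corank at most one, a proof of which was announced in 2026. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} have drawn other Hasse principles from that result. We keep $(\mathrm{C}_k)$ in the statements so that the dependence on it is visible. No other conjectural input is used.

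\begin{theorem}\label{thm:conics}
Assume $(\mathrm{C}_k)$ and let $(P,w)$ be admissible. Let $X$ be a smooth proper variety over $k$, with a morphism $f:X\to\PP^1_k$ whose generic fibre is birational to a product of $m$ conics. Suppose that the classes of these conics in $\Br k(t)$ are unramified on $\PP^1_k$ away from the closed point $P=0$, where they have residues $a_1,\dots,a_m\in A^*/A^{*2}$. Suppose that $A(\sqrt{a_1},\dots,\sqrt{a_m})/A$ is unramified above $w$, and that the values of the classes at $t=\infty$ split over $k_w$.

Then $X$ satisfies the Hasse principle. If $X(k)$ is non-empty then it is Zariski dense, and when $k=\QQ$ it is also dense in $X(\RR)$.
\end{theorem}

These fibrations have rank four, the rank being the degree of the locus of non-split fibres. For $m=1$ the Hasse principle is classical and needs no extra hypotheses. See Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS} for Ch\^atelet surfaces, and Colliot-Th\'el\`ene \cite{CT}, following Salberger, for general conic bundles of rank four. Those proofs use the fact that the splitting field is quadratic over $A$. When the residues generate a larger group, the conclusion was, as far as we know, only available under Schinzel's hypothesis.

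For arbitrary splitting fields, Harpaz, Wei and Wittenberg \cite{HWW} treat rank at most two. Over $\QQ$, Browning and Schindler \cite{BS} treat rank three when one non-split fibre lies over a rational point, and the work of Matthiesen \cite{M} allows any number of such fibres over rational points. Under restrictions on the splitting fields, further cases with points of degree at most three appear in \cite{HWW}, in Shute \cite{Shute}, and in Achenjang and Woo \cite{AW}.

Our second application concerns the equation
\begin{equation}\label{eq:norm}
aP(t)=N_{K/k}(x)\neq 0,
\end{equation}
where $a\in k^*$ and $K/k$ is a finite extension. Its counterpart for quadratic polynomials over $\QQ$ was settled by Browning and Heath-Brown \cite{BHB} and by Derenthal, Smeets and Wei \cite{DSW}.

\begin{theorem}\label{thm:norm}
Assume $(\mathrm{C}_k)$. Let $(P,w)$ be admissible, with $a$ a unit at $w$ and $K/k$ unramified above $w$. Suppose that $K/k$ satisfies the Hasse norm principle, and that at every place $v$ each square in $k_v^*$ is a norm from $K\otimes_k k_v$. If \eqref{eq:norm} is soluble in every completion of $k$, then its $k$-points are Zariski dense. When $k=\QQ$ they are also dense in the real points.
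\end{theorem}

The condition on squares holds for every multiquadratic extension. For instance, the theorem applies to $a(t^4-t-1)=N_{\QQ(\sqrt{-1},\sqrt2)/\QQ}(x)$ for any integer $a$ coprime to $283$.

Both results come from an auxiliary variety. Let $L/A$ be an arbitrary finite extension and let $b\in A^*$. Define $Y$ over $k$ by
\begin{equation}\label{eq:Y}
\lambda-\theta\mu=b\,N_{L/A}(x)\,z^2,
\end{equation}
where $(\lambda,\mu)\in\mathbb{A}^2_k$, $x\in R_{L/k}\mathbb{G}_m$ and $z\in R_{A/k}\mathbb{G}_m$. Setting $z=1$ gives a dense open subset of the variety which Harpaz and Wittenberg \cite[\S 9.2.2]{HW} associate to $P$, $L$ and $b$.

\begin{theorem}\label{thm:main}
Assume $(\mathrm{C}_k)$. Let $(P,w)$ be admissible, and suppose that $b$ is a unit and $L/A$ is unramified at the places above $w$. Suppose that $Y(k_v)\neq\emptyset$ for all $v$. Let $S$ be a finite set of places with $w\notin S$, and let $(\lambda_v,\mu_v,x_v,z_v)\in Y(k_v)$ for $v\in S$.

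Then there exists $x\in L^*$, arbitrarily close to $x_v$ for all $v\in S$, such that \eqref{eq:Y} has solutions over $k$ with infinitely many different values of $(\lambda:\mu)$. If $k=\QQ$ and $\infty\in S$, these values accumulate at $(\lambda_\infty:\mu_\infty)$.
\end{theorem}

This falls short of the conjecture of Harpaz and Wittenberg in two ways. We have no control over the primes dividing $z$, which is why our applications concern fibres that are insensitive to squares. Moreover, at finite places we only prescribe $\lambda-\theta\mu$ modulo squares, so we do not obtain weak approximation on $X$.

In \cite{BHB,BS,M} the auxiliary variety is studied by counting. A binary quartic form takes only about $B^{1/2}$ values up to $B$, and we proceed differently. For fixed $x$, the equation \eqref{eq:Y} defines a $4$-covering of a quadratic twist of a fixed elliptic curve. We choose $x$ so that this covering is everywhere locally soluble and the $2$-Selmer group of the twist has order two.

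Forcing rational points by shrinking Selmer groups is Swinnerton-Dyer's idea; see \cite{SSD}. The twisting procedure is that of Mazur and Rubin \cite{MR}. Our use of the place $w$, and of a last prime which is invisible to the Selmer group, is modelled on the work of Harpaz and Skorobogatov \cite{HS} on Kummer varieties. What we add is that the twist can be taken through norms from an arbitrary field $L$, and that a soluble $4$-covering with prescribed local behaviour can be built along with it. The $4$-covering controls $\lambda-\theta\mu$ itself, rather than just its norm, and this is what Theorem \ref{thm:conics} requires.

The two applications are derived in \S\ref{s:deduce}. In \S\ref{s:curves} we describe the curves of genus one contained in $Y$. The Selmer group is cut down in \S\ref{s:selmer}, and the element $x$ is constructed in \S\ref{s:twist}.

\section{Theorem \ref{thm:main} implies Theorems \ref{thm:conics} and \ref{thm:norm}}\label{s:deduce}

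We write $A_v=A\otimes_k k_v$ and $L_v=L\otimes_k k_v$. The first task is to find a suitable $b$.

\begin{lemma}\label{lem:b}
Assume $(\mathrm{C}_k)$, let $(P,w)$ be admissible and let $L/A$ be unramified above $w$. For each place $v$ let $t_v\in k_v$ satisfy $P(t_v)\neq0$, with $t_v-\theta$ a unit for $v=w$ and for almost all $v$. Suppose that the id\`ele $(t_v-\theta)_v$ of $A$ has trivial Artin symbol in the maximal abelian subextension of $L/A$. Then there are infinitely many $t\in k$ such that
\begin{equation}\label{eq:class}
\frac{t-\theta}{t_v-\theta}\in k_v^*\,N_{L/A}(L_v^*)\,A_v^{*2}
\quad\text{for every place } v .
\end{equation}
If $k=\QQ$ then these $t$ accumulate at $t_\infty$.
\end{lemma}

\begin{proof}
By Artin reciprocity and the norm limitation theorem, there exist $b\in A^*$ and an id\`ele $(x_v)$ of $L$ such that $t_v-\theta=bN_{L/A}(x_v)$ for all $v$. Choose $y\in L^*$ close to $x_w$, and replace $b$ by $bN_{L/A}(y)$ and $x_v$ by $x_v/y$. Then $b$ is a unit above $w$, and $(t_v,1,x_v,1)\in Y(k_v)$ for all $v$. We apply Theorem \ref{thm:main} with $S$ the set of infinite places, and put $t=\lambda/\mu$ for the solutions with $\mu\neq0$.
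\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conics}]
By Faddeev's exact sequence, the class of the $i$th conic is
\[
\mathcal{A}_i=\gamma_i+\Cores_{A/k}(a_i,t-\theta), \qquad \gamma_i\in\Br k .
\]
Since $\mathcal{A}_i$ is unramified at infinity, $N_{A/k}(a_i)$ is a square and $\gamma_i=\mathcal{A}_i(\infty)$. Put $L=A(\sqrt{a_1},\dots,\sqrt{a_m})$.

Suppose that $X$ has points everywhere locally. As $X$ is smooth, for every $v$ there exists $t_v\in k_v$ with $P(t_v)\ne0$ and $\mathcal{A}_i(t_v)=0$ for all $i$. For $v=w$, and for almost all $v$, the classes $\gamma_i$ split over $k_v$ and $L/A$ is unramified above $v$. At these places we take any $t_v\in\fo_v$ for which $P(t_v)$ is a unit. This is possible since the residue field has at least five elements. Global reciprocity gives
\[
\sum_v\inv_v\Cores_{A/k}(a_i,t_v-\theta)=-\sum_v\inv_v\gamma_i=0
\]
for each $i$, so that Lemma \ref{lem:b} applies.

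The homomorphism $\Cores_{A/k}(a_i,\cdot):A_v^*\to\Br k_v$ kills squares and norms from $L_v$. It also kills $k_v^*$, because $N_{A/k}(a_i)$ is a square. Hence \eqref{eq:class} shows that $\mathcal{A}_i(t)$ is everywhere locally trivial, and so trivial. Thus infinitely many fibres of $f$ are $k$-rational, which gives the Hasse principle and Zariski density.

When $k=\QQ$ we may take $t_\infty$ to lie below any point in a dense open subset of $X(\RR)$. The real density then follows from the implicit function theorem and real approximation on the fibres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Let $N$ be the splitting field of $P$. We shall see at the start of \S\ref{s:curves} that the inertia groups of $N/k$ above $w$ are generated by transpositions, so together they generate $S_4$. The Galois closure of $K/k$ is unramified above $w$, and it is therefore linearly disjoint from $N$. It follows that $L=K\otimes_kA$ is a field. It also follows that the maximal abelian subextension of $L/A$ is $K'A$, where $K'$ is the maximal abelian subextension of $K/k$.

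For each $v$ choose $t_v$ such that $aP(t_v)$ is a non-zero local norm from $K$. For $v=w$ and for almost all $v$, we may again take any $t_v\in\fo_v$ with $P(t_v)$ a unit. The Artin symbol of $(t_v-\theta)_v$ in $K'A/A$ corresponds to that of $(P(t_v))_v$ in $K'/k$. The latter equals the symbol of $(aP(t_v))_v$, which is trivial.

Let $t$ be as in Lemma \ref{lem:b}. On taking norms in \eqref{eq:class}, we see that $P(t)/P(t_v)$ is the product of a square and a norm from $K\otimes_kk_v$. Hence $aP(t)$ is a norm everywhere locally, and so a global norm. Thus infinitely many fibres of \eqref{eq:norm} are trivial torsors under the norm one torus. The rational points of a torus are Zariski dense and satisfy real approximation, so we conclude as before.
\end{proof}

\section{From norm equations to curves of genus one}\label{s:curves}

For the rest of the paper we work under the hypotheses of Theorem \ref{thm:main}. Put
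\[
F(\lambda,\mu)=\mu^4P(\lambda/\mu)=N_{A/k}(\lambda-\theta\mu).
\]
Since $\val_w(\Delta)=1$, the reduction of $P$ at $w$ has one double root and two simple roots. By Hensel's lemma $P=Q_1Q_2$ over $\fo_w$, where $Q_1$ and $Q_2$ are quadratics whose discriminants have valuations $1$ and $0$. In particular, an inertia group above $w$ acts on the roots of $P$ through a transposition.

Let $E$ be the Jacobian of the curve $y^2=F(\lambda,\mu)$. In terms of the usual invariants $I,J$ of $F$, it has the model $y^2=x^3-27Ix-27J$, of discriminant $2^43^{12}\Delta$. For $c\in k^*$, the Jacobian of
\[
C_c:\quad cy^2=F(\lambda,\mu)
\]
is the quadratic twist $E^c$. We identify all the groups $E^c[2]$ with $M=E[2]$.

The map which sends a point $Q$ to $2Q$ minus the hyperelliptic class makes $C_c$ a $2$-covering of $E^c$. Its fibre over the origin is the set of roots of $P$, on which $M$ acts as the Klein four-group. Thus the class
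\[
\alpha\in H^1(k,M)
\]
of this covering is non-zero and independent of $c$. Moreover, Galois acts on $M$ through the quotient $S_3=\mathrm{GL}_2(\FF_2)$ of $S_4$. In particular $M(k)=0$.

For $\beta\in A^*$, let $D_\beta\subset\PP(A)\cong\PP^3_k$ be defined by the condition $\beta z^2\in k+k\theta$. By Euler's formulae its equations are
\begin{equation}\label{eq:D}
\Tr_{A/k}\left(\frac{\beta z^2}{P'(\theta)}\right)=
\Tr_{A/k}\left(\frac{\theta\beta z^2}{P'(\theta)}\right)=0 .
\end{equation}
Over $\bar k$ these are two diagonal quadrics whose coefficients have pairwise distinct ratios. Hence $D_\beta$ is a smooth curve of genus one. Writing $\beta z^2=\lambda-\theta\mu$, we obtain a morphism
\[
\pi:D_\beta\to\PP^1_k, \qquad z\mapsto(\lambda:\mu),
\]
of degree $8$, which is \'etale away from the roots of $P$. These curves are familiar from explicit $4$-descent \cite{MSS}.

\begin{lemma}\label{lem:D}
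Let $c=N_{A/k}(\beta)$. Then $D_\beta$ is a torsor under $E^c$ whose class is killed by $4$. It has a $k_v$-point at each finite place $v\nmid2$ such that $P\in\fo_v[t]$ and such that $\Delta$ and $\beta$ are units above $v$.
\end{lemma}

\begin{proof}
The map $z\mapsto(\lambda,\mu,N_{A/k}(z))$ is a morphism $D_\beta\to C_c$ of degree $4$. Over $\bar k$ it is the quotient by the group $(\ZZ/2\ZZ)^2$ of even sign changes of the four coordinates of $z$, modulo $-1$. A finite morphism between curves of genus one is \'etale, so this group acts by translations. The induced isogeny from the Jacobian of $D_\beta$ to $E^c$ therefore has the full $2$-torsion as its kernel. Hence that Jacobian can be identified with $E^c$ in such a way that $2[D_\beta]=[C_c]$. Since $2[C_c]=0$, the first claim follows.

At a place $v$ as in the statement, \eqref{eq:D} reduces to a smooth curve of genus one over a finite field. Such a curve has a rational point, which lifts by Hensel's lemma.
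\end{proof}

To prove Theorem \ref{thm:main} we need to find $x\in L^*$ such that $D_\beta(k)$ is infinite for $\beta=bN_{L/A}(x)$. It will be enough to prescribe $x$ modulo squares at the places of $S$. Indeed, \eqref{eq:Y} is preserved by $(x,z)\mapsto(xy^2,z/N_{L/A}(y))$, and $y\in L^*$ can be chosen by weak approximation.

\section{Handling the Selmer group}\label{s:selmer}

\subsection{Local conditions}

For a place $v$ and $c\in k_v^*$, let $\cL_v(c)\subset H^1(k_v,M)$ be the image of $E^c(k_v)/2E^c(k_v)$ under the Kummer map. It depends only on $c$ modulo squares. There is just one non-degenerate alternating pairing on $M$, so the Weil pairings of all the twists agree. Hence every $\cL_v(c)$ is isotropic for one and the same local Tate pairing. For finite $v$, let $H^1_\nr(k_v,M)$ be the group of classes that vanish over the maximal unramified extension $k_v^\nr$.

The next result is standard (cf.~\cite[\S2]{MR}).

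\begin{lemma}\label{lem:local}
Let $v\nmid6$ be a finite place with $P\in\fo_v[t]$.
\begin{enumerate}
\item If $\val_v(\Delta)\leq1$ and $\val_v(c)$ is even, then $\cL_v(c)=H^1_\nr(k_v,M)$.
\item If $\val_v(\Delta)=0$ and $\val_v(c)$ is odd, then $\cL_v(c)\cap H^1_\nr(k_v,M)=0$.
\item If $M(k_v)=0$, then $H^1(k_v,M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $v$ is odd, both $\cL_v(c)$ and $H^1_\nr(k_v,M)$ have order $\#M(k_v)$, while $H^1(k_v,M)$ has order $(\#M(k_v))^2$. This gives (3).

In case (1) the curve $E^c$ has reduction type $\mathrm{I}_0$ or $\mathrm{I}_1$, so the special fibre of its N\'eron model is connected. Hence $E^c(k_v^\nr)$ is $2$-divisible and $\cL_v(c)\subset H^1_\nr(k_v,M)$. Comparing orders gives equality.

In case (2) inertia acts on $E^c[2^\infty]$ through $-1$, whence $E^c(k_v^\nr)[2^\infty]=M$. Every class in $E^c(k_v)/2E^c(k_v)$ is represented by a point of $2$-power order, and so by a point of $M$. A non-zero point of $M$ is not divisible by $2$ over $k_v^\nr$, so its Kummer class is ramified.
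\end{proof}

We enlarge $S$, choosing an arbitrary point of $Y(k_v)$ at each new place. In this way we may assume that $S$ contains the infinite places and the places above $6$. We may also assume that, outside $S\cup\{w\}$, the polynomial $P$ is integral, $\Delta$ and $b$ are units, and $L/k$ is unramified. We still have $w\notin S$.

By a \emph{local datum} $\Sigma$ we mean a finite set $S$ with these properties, together with points $(\lambda_v,\mu_v,x_v,z_v)\in Y(k_v)$ for $v\in S$. Put
\[
c_v=N_{A/k}\bigl(bN_{L/A}(x_v)\bigr)\qquad(v\in S).
\]
Writing $s_v$ for the localisation of $s$ at $v$, we define the finite group
\[
\Sel(\Sigma)=\left\{s\in H^1(k,M):
\begin{array}{ll}
s_v\in\cL_v(c_v)&\text{for } v\in S\\
s_v\in H^1_\nr(k_v,M)&\text{for } v\notin S
\end{array}\right\}.
\]
At this stage the $c_v$ are not required to come from a global element.

\subsection{Reduction to a single class}

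We need primes which detect a given Selmer class and have a factor of degree one in $L$. The place $w$ guarantees that these two demands are compatible. Fix an embedding $L\subset\bar k$, and write $G_k\supset G_A\supset G_L$ for the absolute Galois groups. A class $s\in H^1(k,M)$ corresponds to a torsor $\Omega_s$ with four geometric points, on which $G_k$ acts through the affine group $M\rtimes S_3\cong S_4$.

\begin{lemma}\label{lem:galois}
The group $G_L$ acts as $S_3$ on the roots of $P$ other than $\theta$. If $s\notin\{0,\alpha\}$, then $G_L$ acts as $S_4$ on $\Omega_s$.
\end{lemma}

\begin{proof}
We first prove both claims for $G_A$. The first is clear, and it shows that $G_A$ surjects onto $\mathrm{Aut}(M)=S_3$.

Let $G_0$ be the kernel of the action of $G_k$ on $M$. Since $H^1(S_3,M)=0$, the restrictions of $\alpha$ and $s$ are linearly independent equivariant homomorphisms $G_0\to M$. The module $M$ is simple with endomorphism ring $\FF_2$. Hence any proper submodule of $M^2$ satisfies a non-trivial $\FF_2$-linear relation, and so $(\alpha,s):G_0\to M^2$ is onto. The kernel of $\alpha$ on $G_0$ lies in $G_A$. Thus $G_A$ induces all the translations of $\Omega_s$, and therefore the whole affine group.

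Choose an inertia group $I_w\subset G_k$ above $w$ whose transposition fixes $\theta$. Then $I_w\subset G_A$. As $L/A$ is unramified at every place above $w$, all $G_A$-conjugates of $I_w$ lie in $G_L$. Some element of $I_w$ acts as a transposition on the three remaining roots. Its image in $\mathrm{Aut}(M)$ has order two, so it acts on $\Omega_s$ as an odd permutation. The lemma follows, since the normal closure of an odd permutation in $S_3$ or $S_4$ is the whole group.
\end{proof}

\begin{lemma}\label{lem:shrink}
Every local datum can be extended to a local datum $\Sigma$ for which $\Sel(\Sigma)\subset\{0,\alpha\}$.
\end{lemma}

\begin{proof}
Suppose that $\Sel(\Sigma)$ contains a class $s\notin\{0,\alpha\}$. It suffices to extend $\Sigma$ to a datum $\Sigma'$ with $\Sel(\Sigma')\subsetneq\Sel(\Sigma)$.

By Lemma \ref{lem:galois} and the Chebotarev density theorem over $L$, there is a prime $\fQ$ of $L$, of degree one over a place $q\notin S\cup\{w\}$ of $k$, whose Frobenius acts on $\Omega_s$ as a $4$-cycle. This is also a Frobenius element at $q$. It has no fixed point on $\Omega_s$, whence $s_q\neq0$. It acts on $M$ with order two, so that $\#M(k_q)=2$. Therefore $s_q$ generates $H^1_\nr(k_q,M)$.

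Let $\fq$ be the prime of $A$ below $\fQ$, and let $\theta_q\in\fo_q$ be the image of $\theta$ in $A_\fq=k_q$. Put $t_q=\theta_q+\varpi$, for a uniformiser $\varpi$ of $k_q$. Then $(t_q-\theta)/b$ has valuation $1$ at $\fq$ and is a unit at the other primes above $q$. Units are local norms from $L$, since $L/A$ is unramified above $q$. Every element of $A_\fq^*$ is a local norm, thanks to $\fQ$. Hence
\[
t_q-\theta=bN_{L/A}(x_q)
\]
for some $x_q\in L_q^*$. We form $\Sigma'$ by adding the place $q$ and the point $(t_q,1,x_q,1)$. Here $c_q=P(t_q)$ has valuation $1$.

Let $s'\in\Sel(\Sigma')$. At each $v\neq q$ the classes $s_v$ and $s'_v$ lie in a common isotropic subgroup; for $v\notin S$ this is $\cL_v(1)$, by Lemma \ref{lem:local}(1). Global reciprocity therefore shows that $s'_q$ is orthogonal to $s_q$. Since $H^1_\nr(k_q,M)$ is its own annihilator, $s'_q$ is unramified. But $s'_q\in\cL_q(c_q)$, and so $s'_q=0$ by Lemma \ref{lem:local}(2). Thus $s'\in\Sel(\Sigma)$ and $s'\neq s$, as required.
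\end{proof}

\section{The choice of twist}\label{s:twist}

Fix a local datum $\Sigma$ as in Lemma \ref{lem:shrink}, extending the points given in Theorem~\ref{thm:main}. Let $S$ now denote its set of places, and put $T=S\cup\{w\}$. We shall realise $\Sigma$ by an element of $L^*$ with a single prime factor outside $T$. This is subject to one sign condition, which can be corrected at $w$.

\subsection{The last prime}

\begin{lemma}\label{lem:sign}
There exists $(\lambda_w,\mu_w,x_w,1)\in Y(k_w)$ such that the element $c_w=N_{A/k}(bN_{L/A}(x_w))$ is a unit and the Hilbert symbols satisfy
\begin{equation}\label{eq:sign}
\prod_{v\in T}(c_v,\Delta)_v=1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda_w,\mu_w\in\fo_w$ be such that $F(\lambda_w,\mu_w)$ is a unit. Then $(\lambda_w-\theta\mu_w)/b$ is a unit above $w$, and so it equals $N_{L/A}(x_w)$ for some $x_w\in L_w^*$. For this choice $c_w=F(\lambda_w,\mu_w)$. As $\val_w(\Delta)=1$, the symbol $(c_w,\Delta)_w$ is the quadratic character $\chi$ of the residue field evaluated at $c_w$. It remains to see that both signs occur.

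The pair $(1,0)$ gives the sign $+1$. For the other sign, write the reduction of $P$ as $(t-r)^2Q(t)$, with $Q$ a monic separable quadratic over a field with $n\geq5$ elements. We have $\sum_t\chi(Q(t))=-1$, and $Q$ has at most two zeros. Hence $\chi(Q(t))=-1$ for at least $(n-1)/2\geq2$ values of $t$. One of these differs from $r$, and any lift of $(t,1)$ gives the sign $-1$.
\end{proof}

\begin{lemma}\label{lem:x}
There exist $x\in L^*$ and a place $q_0\notin T$ of $k$ such that
\begin{enumerate}
\item $x\in x_vL_v^{*2}$ for all $v\in T$;
\item $x$ is a unit outside $T\cup\{q_0\}$;
\item $H^1(k_{q_0},M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU$ be the open group of id\`eles of $L$ which are squares above $T$ and units elsewhere. Let $H/L$ be the finite abelian extension corresponding to $L^*\cU$. The quadratic character attached to $\Delta$ is trivial on $\cU$, so that $\sqrt\Delta\in H$.

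Let $\xi$ be the id\`ele with components $x_v$ for $v\in T$ and $1$ elsewhere, and let $\sigma\in\Gal(H/L)$ be its Artin symbol. Then $\sigma$ multiplies $\sqrt\Delta$ by
\[
\prod_{v\in T}(N_{L/k}(x_v),\Delta)_v
=\prod_{v\in T}(c_v,\Delta)_v\prod_{v\in T}(N_{A/k}(b),\Delta)_v .
\]
The first product on the right is $1$ by \eqref{eq:sign}. The second is $1$ by the product formula, since $b$ and $\Delta$ are units outside $T$.

Recall that $N$ is the splitting field of $P$. Lemma \ref{lem:galois} gives $\Gal(LN/L)=S_3$, whence $H\cap LN=L(\sqrt\Delta)$. There is therefore an element of $\Gal(HN/L)$ which restricts to $\sigma^{-1}$ on $H$ and to a $3$-cycle on $LN$. By the Chebotarev density theorem, it is a Frobenius element for a prime $\fQ_0$ of $L$, of degree one over a place $q_0\notin T$.

The product of $\xi$ with a uniformiser at $\fQ_0$ has trivial Artin symbol in $H/L$. It therefore lies in $x\,\cU$ for some $x\in L^*$, and this gives (1) and (2). A $3$-cycle fixes no non-zero point of $M$, so that (3) follows from Lemma \ref{lem:local}(3).
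\end{proof}

\subsection{Completion of the proof}

Take $x$ as in Lemma \ref{lem:x}, and put
\[
\beta=bN_{L/A}(x),\qquad c=N_{A/k}(\beta).
\]
We first check that $D_\beta$ has points everywhere locally. For $v\in T$, the element $\beta$ differs from $\lambda_v-\theta\mu_v$ by a square in $A_v^*$, which gives a point of $D_\beta(k_v)$. For $v\notin T\cup\{q_0\}$ we use Lemma \ref{lem:D}. Finally, $H^1(k_{q_0},E^c)[2]$ is a quotient of $H^1(k_{q_0},M)=0$. As the class of $D_\beta$ is killed by $4$, it is trivial over $k_{q_0}$. Hence
\[
[D_\beta]\in\Sha(E^c)[4].
\]

Next we compute the $2$-Selmer group of $E^c$. For $v\in S$ we have $\cL_v(c)=\cL_v(c_v)$. At each place outside $S\cup\{q_0\}$, including $w$, the valuation of $c$ is even. Lemma \ref{lem:local}(1) then gives $\cL_v(c)=H^1_\nr(k_v,M)$. At $q_0$ there is no condition. Thus
\[
\Sel_2(E^c)=\Sel(\Sigma)\subset\{0,\alpha\}.
\]
Equality holds, since $C_c$ is dominated by $D_\beta$ and so is everywhere locally soluble.

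Because $M(k)=0$, the group $\Sel_2(E^c)$ is the $2$-torsion of the $2^\infty$-Selmer group, which therefore has corank at most one. It follows that $\Sha(E^c)[2^\infty]$ is finite. This is trivial in corank zero, and it is $(\mathrm{C}_k)$ in corank one. By a theorem of Cassels \cite{Cassels}, this finite group carries a non-degenerate alternating pairing, so that $\Sha(E^c)[2]$ has even dimension over $\FF_2$. The exact sequence
\[
0\to E^c(k)/2E^c(k)\to\Sel_2(E^c)\to\Sha(E^c)[2]\to0
\]
now shows that $\Sha(E^c)[2^\infty]=0$ and that $E^c(k)$ has rank one.

Hence $D_\beta\cong E^c$, and $D_\beta(k)$ is infinite. Each of its points is represented by an element $z\in A^*$ that solves \eqref{eq:Y}. Since $\pi$ is finite, infinitely many values of $(\lambda:\mu)$ occur. In view of the remark at the end of \S\ref{s:curves}, this proves the first assertion of Theorem \ref{thm:main}.

It remains to treat the real place when $k=\QQ$. Let $U\subset\PP^1(\RR)$ be the set of points $(\lambda:\mu)$ with $\lambda-\theta\mu\in\RR^*\beta A_\infty^{*2}$. It contains $(\lambda_\infty:\mu_\infty)$, and it is the image of $D_\beta(\RR)$ with the roots of $P$ removed.

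If $P$ has no real root then $U=\PP^1(\RR)$. Otherwise the real roots cut $\PP^1(\RR)$ into two or four arcs. The sign patterns of $\lambda-\theta\mu$ on these arcs are pairwise distinct up to a common sign, so $U$ is a single arc. In either case $U$ is connected, and $\pi$ restricts to a finite covering map from the real points above $U$ onto $U$. Hence the image of each connected component of $D_\beta(\RR)$ contains $U$.

The set $D_\beta(\QQ)$ is an orbit of the infinite group $E^c(\QQ)$, and so it is dense in at least one component of $D_\beta(\RR)$. Its image is therefore dense in $U$, which completes the proof of Theorem \ref{thm:main}.

\end{document}
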